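# A critical exponent for single-point blow-up in the fractional heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonconstant radially nonincreasing solutions of $u_t=\Delta u+u^p$ can blow up only at the origin. We prove that the same statement for $u_t+(-\Delta)^su=u^p$ in $\mathbb R^N$, $0<s<1$, is true if and only if $p>1+\frac2{N+2}$. For smaller $p$, and at the critical value, almost every such blow-up solution becomes infinite at every point. For all $p>1$ we find the exact generic blow-up profile. It has no logarithmic correction, and its length scale is $(T-t)^{1/2}$ for every $s$.

## 1. Introduction

Let $N\ge1$, $0<s<1$, $p>1$, and
$$\Lambda f(x)=(-\Delta)^sf(x)=c_{N,s}\,\mathrm{P.V.}\!\int\frac{f(x)-f(y)}{|x-y|^{N+2s}}\,dy .$$
For $0\le u_0\in L^\infty(\mathbb R^N)$, $u_0\not\equiv0$, let $u$ be the mild solution of
$$u_t+\Lambda u=u^p,\qquad u(\cdot,0)=u_0, \tag{1.1}$$
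and let $T=T(u_0)$ be its maximal existence time. Let $\mathcal R$ be the class of such data that are radial, nonincreasing in $|x|$, and not a.e. constant. Put
$$\beta=\frac1{p-1},\qquad \kappa=\beta^\beta,\qquad \tau=T-t,\qquad p_*=1+\frac2{N+2}.$$
Thus $p>p_*$ if and only if $\beta-N/2<1$.

### Previous results

For $s=1$, single-point blow-up of radially decreasing solutions holds for every $p>1$. This goes back to Weissler [18] and Friedman–McLeod [8]; see [14, §24]. The stable final profile is a universal multiple of $(|\log|x||/|x|^2)^\beta$ [3, 12]. Matano and Merle [11] proved that radial blow-up is generically of type I, meaning $\|u(t)\|_\infty\le C\tau^{-\beta}$, also for supercritical $p$.

Much less is known for $s<1$.

- Sugitani [17] found the Fujita exponent $1+2s/N$.
- Ferreira and de Pablo [7] proved the type I rate when $p<1+2s/N$ or when the solution is strictly increasing in time.
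- Deng, Sire, Wei and Wu [5] obtained results of Giga–Kohn type for $s=1/2$ in part of the subcritical range. The recent paper [15] treats the different operator $(\partial_t-\Delta)^s$ and discusses the obstacles for (1.1).
- Chen, Wei and Zhou [4] constructed particular type II solutions that concentrate at prescribed points, for $p=\frac{N+2s}{N-2s}$ and $4s<N<6s$.

Pérez-Llanos and Rossi [13] have single-point blow-up results for a related equation with an integrable kernel. To my knowledge, neither the blow-up set of general radially decreasing solutions of (1.1) nor their generic profile was known for any $s<1$.

### New results

**Theorem 1.** Let $p>p_*$, $u_0\in\mathcal R$ and $T<\infty$. Then the origin is the only blow-up point. Moreover, there are $c>0$ and $t_0<T$ such that
$$u(x,t)\le\big(u(0,t)^{1-p}+c|x|^2\big)^{-\beta}\qquad(|x|\le1,\ t_0\le t<T).$$

There is no upper bound on $p$, no assumption on the blow-up rate, and no monotonicity in time.

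Call $u_0$ *regular* if $T(u_0)<\infty$ and $|T(\mu u_0)-T(u_0)|\le C|\mu-1|$ for all $\mu$ near $1$.

**Theorem 2.** No symmetry is assumed here.

1. Let $0\le\phi\in L^\infty$, $\phi\not\equiv0$. The $\lambda>0$ with $T(\lambda\phi)<\infty$ form a half-line, and $\lambda\phi$ is regular for almost every such $\lambda$. If $\phi\in C_c^2$, then $\lambda\phi$ is regular for all large $\lambda$.
2. For every $p>1$, regular data give type I blow-up.
3. If $p\le p_*$ and $u_0$ is regular with compact support, then $u(x,t)\to\infty$ as $t\to T$ for every $x\in\mathbb R^N$.

Hence **the Friedman–McLeod theorem holds for (1.1) exactly when $p>p_*$.** The next result shows that the bound in Theorem 1 is also sharp.

**Theorem 3.** Let $p>1$ and let $u_0\in\mathcal R$ be regular. There is $A>0$ with the following properties.

1. As $t\to T$, $\ \tau^\beta u(\sqrt\tau\,y,t)\to\kappa(1+A|y|^2)^{-\beta}$ uniformly in $y\in\mathbb R^N$.
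2. If $p>p_*$, then $(\tau+A|x|^2)^\beta u(x,t)\to\kappa$ as $(x,t)\to(0,T)$. The limit $u(x,T)$ exists for $x\ne0$, and $u(x,T)\sim\kappa(A|x|^2)^{-\beta}$ as $x\to0$.
3. If $p\le p_*$, then, as $t\to T$ and locally uniformly in $x\neq0$,
$$u(x,t)\sim\frac{c_{N,s}\,m_A}{|x|^{N+2s}}\int_\tau^1\sigma^{N/2-\beta}d\sigma,\qquad m_A=\kappa\int_{\mathbb R^N}\frac{dy}{(1+A|y|^2)^{\beta}}.$$

The scaling $u\mapsto\lambda^{2s\beta}u(\lambda x,\lambda^{2s}t)$ multiplies $A$ by $\lambda^{2-2s}$, so every $A>0$ occurs. When $p\le p_*$, we make no claim about the null set of amplitudes that are not regular.

### Method

The main idea comes from Kavallaris, Lacey and Nikolopoulos [9, Lemma 3.3], who studied a MEMS equation with a nonlocal reaction coefficient. They use a Friedman–McLeod function $J$ with a small parameter $\varepsilon$. As long as $J\ge0$, integration gives a pointwise bound, and this bound controls the nonlocal term. The power of $\varepsilon$ in that control is good enough to keep $J$ positive.

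We apply this loop to nonlocal diffusion. The term to be controlled is the Riesz potential that appears when (1.1) is written in dimension $N+2$, and the loop closes with a gain of $\varepsilon^s$.

The lower bounds use a two-point concavity argument in the spirit of [10]. They also use the a.e. differentiability of a monotone function, as in Struwe's monotonicity trick [16].

## 2. Preliminaries

The kernel $P_t$ of $e^{-t\Lambda}$ is radially decreasing and satisfies
$$P_t(x)\asymp t\,(t^{1/2s}+|x|)^{-N-2s},\qquad |\nabla P_t|\le Ct^{-1/2s}P_t. \tag{2.1}$$
The first estimate is from [1]. The second follows from it and the identity $-r^{-1}\partial_rP_t^{(N)}=2\pi P_t^{(N+2)}$, which is inherited from the Gaussian by subordination.

The solution satisfies Duhamel's formula
$$u(t)=P_t*u_0+\int_0^tP_{t-\sigma}*u(\sigma)^p\,d\sigma \tag{2.2}$$
and is the increasing limit of its Picard iterates. In particular, radial monotonicity is preserved. We use the standard comparison principle for bounded sub- and supersolutions, with initial values attained in $L^1_{\rm loc}$. Comparison with the ODE gives
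$$\|u(t)\|_\infty\ge\kappa\tau^{-\beta}. \tag{2.3}$$
If $\Psi$ is concave and $f$ is scalar or vector valued, the integral formula for $\Lambda$ gives
$$\Lambda\Psi(f)\ge\nabla\Psi(f)\cdot\Lambda f. \tag{2.4}$$

**Lemma 4.** On each compact subinterval of $(0,T)$ we have $|\nabla^ju|\le C_ju$ in $\mathbb R^N$ for all $j$. In particular, $u$ is a classical solution and (1.1) can be differentiated in $x$.

*Proof.* Let $W=P_1*u_0$. By (2.1), $W(x+h)\asymp W(x)$ for $|h|\le1$, and $P_t*W\le CW$ for bounded $t$. On compact subintervals of $(0,T)$ we have $P_t*u_0\le u\le CP_t*u_0$, so $u\asymp W$.

Put $\|f\|_\gamma=\sup_xW(x)^{-1}\|f\|_{C^\gamma(B_1(x))}$ and $\delta_hf=f(\cdot+h)-f$. For noninteger $\gamma$ and any integer $k>\gamma$, the finite difference characterization of Hölder spaces gives the equivalent norm
$$\|f\|_0+\sup_{0<|h|\le1}|h|^{-\gamma}\|\delta_h^kf\|_0 .$$
Fix an irrational $\alpha\in(0,s)$. By (2.1), $|\delta_hP_t|\le C|h|^\alpha t^{-\alpha/2s}(P_t+P_t(\cdot+h))$. Writing $\delta_h^{k+1}(P_t*f)=\delta_hP_t*\delta_h^kf$, we get
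$$\|P_t*f\|_{(n+1)\alpha}\le Ct^{-\alpha/2s}\|f\|_{n\alpha},\qquad n=0,1,2,\dots$$
Since $u\asymp W$ and $W$ is bounded, a bound on $\|u\|_{n\alpha}$ gives one on $\|u^p\|_{n\alpha}$. Duhamel's formula from a positive time then bounds $\|u\|_{(n+1)\alpha}$ at later times. Induction on $n$ finishes the proof. ∎

Let $\bar u(\rho,t)$ be the mean of $u(\cdot,t)$ over $B_\rho\subset\mathbb R^N$. The next bound is the classical Jensen argument, as in [17].

**Lemma 5.** If $0<\sigma\le T-t$, then $P_\sigma*u(t)\le\kappa\sigma^{-\beta}$. If also $u_0\in\mathcal R$, then $\bar u(\rho,t)\le C\sigma^{-\beta}$ for all $\rho\ge\sigma^{1/2s}$.

*Proof.* By Jensen's inequality, $y(t')=(P_{t+\sigma-t'}*u(t'))(x)$ satisfies $y'\ge y^p$ on $(t,t+\sigma)$. Hence $y(t)\le\kappa\sigma^{-\beta}$. Taking $x=0$ and using (2.1) gives the second claim for $\rho=\sigma^{1/2s}$. Finally, $\bar u$ is nonincreasing in $\rho$. ∎

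Now let $u_0\in\mathcal R$, and put $d=N+2$, $D=-r^{-1}\partial_r$ and $w=Du$. We regard $u$ and $w$ as smooth radial functions on $\mathbb R^d$. Let $L$ be the operator $(-\Delta)^s$ on $\mathbb R^d$, with kernel $K(z)=c_{d,s}|z|^{-d-2s}$.

**Lemma 6.** We have $w>0$ in $\mathbb R^d\times(0,T)$, and
$$w_t+Lw=pu^{p-1}w,\qquad u_t+Lu=u^p+Iw, \tag{2.5}$$
where $Iw(x)=\gamma_0\int_{\mathbb R^d}w(y)|x-y|^2K(x-y)\,dy$ and $\gamma_0=\gamma_0(N,s)>0$.

*Proof.* On radial functions, $D\Delta_N=\Delta_dD$ and $\Delta_N=\Delta_d+2D$. Let $f$ be radial, smooth and bounded, with bounded derivatives. Uniqueness for the heat equation gives
$$De^{\sigma\Delta_N}f=e^{\sigma\Delta_d}Df,\qquad e^{\sigma\Delta_N}f=e^{\sigma\Delta_d}f+2\sigma e^{\sigma\Delta_d}Df .$$
Insert these in $(-\Delta)^sf=c_s\int_0^\infty(f-e^{\sigma\Delta}f)\sigma^{-1-s}d\sigma$. We obtain Bochner's relation $D\Lambda f=LDf$ (cf. [6]) and
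$$Lf-\Lambda f=2c_s\int_0^\infty\sigma^{-s}e^{\sigma\Delta_d}Df\,d\sigma .$$
If $Df\ge0$, Tonelli's theorem shows that the right side is the convolution of $Df$ with a positive multiple of $|z|^{2-d-2s}$. This proves (2.5).

Finally, $w\ge0$, and $w(t')\not\equiv0$ for small $t'>0$. Hence $w(t)\ge e^{-(t-t')L}w(t')>0$. ∎

## 3. The nonlocal Friedman–McLeod estimate

**Proposition 7.** Let $p>1$, $u_0\in\mathcal R$ and $T<\infty$. There are $t_0<T$, $c>0$, $b\in(0,1)$ and $\Gamma\ge0$, with $\Gamma=0$ if $p>p_*$, such that
$$w\ge cu^p\quad\text{and}\quad u^{1-p}\ge u(0,t)^{1-p}+c|x|^2 \tag{3.1}$$
whenever $|x|\le1$, $t_0\le t<T$ and $u(x,t)^{p-1}>\Gamma\tau^{-b}$.

Theorem 1 follows at once from this and radial monotonicity.

*Proof.* **Step 1: the auxiliary function.** Fix $t_0\in(0,T)$ with $T-t_0\le1$. By (2.2), $u\ge c_0>0$ for $|x|\le2$ and $t_0\le t<T$.

Fix a radial nonincreasing $\eta\in C_c^\infty(\mathbb R^d)$ with $\eta=1$ on $B_1$ and $\eta=0$ outside $B_2$. We have $L\eta<0$ wherever $\eta=0$. So $\{L\eta\ge0\}$ is a compact subset of $\{\eta>0\}$, and $L\eta\le C_0\eta$ for some $C_0>0$.

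Let $\theta=\max\{s,\beta-N/2\}$. Choose $q$ with $1+s(p-1)\le q<p$, and put
$$b=q/p,\qquad V=u^{p-1},\qquad F(u)=u^p+u^q,\qquad g(t)=a\tau^{-q\beta}.$$
The constants $a$ and $\nu<1$ are chosen as follows.

- If $p>p_*$, take $a=0$ and $\nu=\theta$.
- If $p\le p_*$, take $q$ so close to $p$ that $\nu:=\theta-(\theta-s)b<1$. Then take $a>0$ with $pa\,(2p/(q\beta))^{q\beta}\le(p-q)/2$.

In both cases
$$pVg\le\tfrac12g'+\tfrac{p-q}2Vu^q. \tag{3.2}$$
Indeed, the first term on the right suffices if $V\tau\le q\beta/(2p)$. Otherwise the second suffices, because $u^q=V^{q\beta}$.

For a small $\varepsilon_0>0$ define
$$\varepsilon(t)=\varepsilon_0\exp\Big(-\int_{t_0}^t\big(C_0+(T-\sigma)^{-\nu}\big)d\sigma\Big),\qquad G=F(u)-g,\qquad J=w-\varepsilon\eta G .$$
Since $\nu<1$, we have $\inf\varepsilon>0$.

We claim that $J>0$ in $\mathbb R^d\times[t_0,T)$ if $\varepsilon_0$ is small. The claim gives $w\ge\frac\varepsilon2u^p$ where $|x|\le1$ and $u^p>2g$. This is the first inequality in (3.1), with $\Gamma=(2a)^{(p-1)/p}$. Integrating from $0$ to $|x|$ gives the second.

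For small $\varepsilon_0$ we have $J(\cdot,t_0)>0$. Also $J=w>0$ outside $B_2$. So if the claim fails, there are a first time $t>t_0$ and a point $x\in B_2$ with
$$J(\cdot,t)\ge0,\qquad J(x,t)=0,\qquad J_t(x,t)\le0 .$$
At this point $\eta>0$ and $G>0$, because $w>0$.

From now on $t$ is fixed. Functions without an argument are evaluated at $x$, and $\int fK$ means $\int_{\mathbb R^d}f(y)K(x-y)\,dy$. The constants do not depend on $\varepsilon_0$, $x$ or $t$. Since $u\ge c_0$ and $G>0$,
$$F'(u)\le C_1V,\qquad g<F(u)\le Cu^p,\qquad Vu^q\ge cu^pV^s. \tag{3.3}$$

**Step 2: a lower bound for the nonlocal term.** Let
$$E(y)=F(u(y))-F(u)-F'(u)(u(y)-u).$$
Then $E\ge0$ by convexity, and $LG=F'(u)Lu-\int EK$. Both $\eta$ and $G$ are radially nonincreasing, so
$$L(\eta G)=\eta LG+GL\eta-\int(\eta-\eta(y))(G-G(y))K\le\eta LG+C_0\eta G .$$
Now use (2.5), $w=\varepsilon\eta G$, and $pVF(u)-F'(u)u^p=(p-q)Vu^q$. We find
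$$-\int JK\ \ge\ J_t+LJ\ \ge\ \varepsilon\eta\Big[(p-q)Vu^q-pVg+g'+\tau^{-\nu}G+\int EK-F'(u)Iw\Big].$$
We have $\frac12g'+\tau^{-\nu}G\ge c\tau^{-\nu}(g+G)\ge c\tau^{-\nu}u^p$. Together with (3.2), (3.3) and $\eta\le1$, this gives
$$F'(u)Iw\ \ge\ \int\Big(\frac J\varepsilon+E\Big)K+cu^p\big(V^s+\tau^{-\nu}\big). \tag{3.4}$$

**Step 3: splitting the nonlocal term.** Put $C_2=2\gamma_0C_1$, assume $C_2\varepsilon_0\le1$, and let
$$\ell=(C_2\varepsilon V)^{-1/2}.$$
Write $Iw=I_1+I_2$, where $I_1$ is the part of the integral over $|x-y|<\ell$.

Young's inequality gives $F'(u)\xi\le\frac12F(\xi)+CF(u)$ for all $\xi\ge0$. Hence $F(u(y))\le2E(y)+Cu^p$, and
$$w(y)\le J(y)+\varepsilon F(u(y))\le2\varepsilon\Big(\frac{J(y)}\varepsilon+E(y)\Big)+C\varepsilon u^p .$$
By the choice of $\ell$,
$$F'(u)I_1\le\int\Big(\frac J\varepsilon+E\Big)K+Cu^p\ell^{-2s}. \tag{3.5}$$

For $|x-y|\ge\ell$ we have
$$|x-y|^2K(x-y)\le C\ell^{-2s}\min\{\ell^{-N},|x-y|^{-N}\}.$$
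By Newton's theorem in $\mathbb R^{N+2}$, the mean of $|x-y|^{-N}$ over the sphere $|y|=r$ is at most $r^{-N}$. Polar coordinates and an integration by parts therefore give
$$I_2\le C\ell^{-2s}\int_0^\infty(-u_r(r))\min\{(r/\ell)^N,1\}\,dr\le C\ell^{-2s}\,\bar u(\ell). \tag{3.6}$$
Recall that $\bar u$ is the $N$-dimensional mean.

**Step 4: the inequality $J\ge0$ controls the mean.** We first show that
$$u(r)\le Cu\,(\ell/r)^{2\beta}\qquad(0<r\le\ell). \tag{3.7}$$
If $r\ge|x|$, this follows from monotonicity. If $u(r)^p\le2g$, it follows from (3.3). In the remaining case, $r\le2$ and $J\ge0$ gives $-u_r(r')\ge\frac\varepsilon2r'\eta(r')u(r')^p$ on $[0,r]$. Integration yields $u(r)^{1-p}\ge c\varepsilon r^2$, which is (3.7).

The bound (3.7) need not be integrable at the origin, so there we use Lemma 5. Let
$$\sigma=\min\{\tau,1/V\},\qquad \rho=\big(\sigma/(C_2\varepsilon)\big)^{1/2}.$$
Then $\sigma^{1/2s}\le\sigma^{1/2}\le\rho\le\ell$ and $(\ell/\rho)^2=1/(V\sigma)$. Lemma 5 gives $\bar u(\rho)\le C\sigma^{-\beta}=Cu\,(\ell/\rho)^{2\beta}$. Since $2\beta-N\le2\theta$ and $\theta>0$,
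$$\bar u(\ell)\le Cu\Big[(\ell/\rho)^{2\beta-N}+\int_\rho^\ell(\ell/r)^{2\beta-N}\frac{dr}r\Big]\le Cu\,(\ell/\rho)^{2\theta}\le Cu\big(1+(V\tau)^{-\theta}\big). \tag{3.8}$$

**Step 5: closing the loop.** Combine (3.4), (3.5), (3.6) and (3.8), and use $\ell^{-2s}\le C\varepsilon_0^sV^s$. The integrals cancel, leaving
$$V^s+\tau^{-\nu}\le C\varepsilon_0^s\big(V^s+V^{s-\theta}\tau^{-\theta}\big).$$
If $p>p_*$, then $V\ge c$ and $\nu=\theta$. If $p\le p_*$, then $g\le Cu^p$ gives $V\ge c\tau^{-b}$. In both cases $V^{s-\theta}\tau^{-\theta}\le C\tau^{-\nu}$. Thus $1\le C\varepsilon_0^s$, which is false for small $\varepsilon_0$. ∎

## 4. Regular data

Let $u_\mu$ be the solution with datum $\mu u_0$, and let $T_\mu$ be its existence time. Define
$$H(\xi,\zeta)=\Big(\frac{\xi^{1-p}+\zeta^{1-p}}2\Big)^{-\beta}.$$

**Lemma 8.** Let $u_0$ be regular. There are $C,k,h_0>0$ such that, for $t$ near $T$, $x\in\mathbb R^N$, $0<\delta<1$ and $|h|\le h_0$,
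$$u(x,t)\le C\tau^{-\beta},\qquad u(x,t)-u_{1-\delta}(x,t)\le C\delta\tau^{-\beta-1}, \tag{4.1}$$
$$H\big(u(x+h,t),u(x-h,t)\big)\ge u_{1-k|h|^2}(x,t). \tag{4.2}$$

*Proof.* We use a concave change of unknown, as in [2]. Let $1\le\mu<\mu'\le2$, and put
$$\gamma=(\mu^{1-p}-\mu'^{\,1-p})\|u_0\|_\infty^{1-p},\qquad\Phi(\xi)=\xi(1+\gamma\xi^{p-1})^{-\beta}.$$
Then $\Phi$ is concave, $\Phi'(\xi)\xi^p=\Phi(\xi)^p$, and $\Phi(\mu'u_0)\ge\mu u_0$. By (2.4), $\Phi(u_{\mu'})$ is a supersolution. Hence
$$u_\mu(t)\le\Phi(u_{\mu'}(t))\le\gamma^{-\beta}\le C(\mu'-\mu)^{-\beta}\qquad(t<T_{\mu'}).$$
By regularity, there is $c>0$ such that $T_{1+2c\tau}>t$ for $t$ near $T$. Taking $\mu=1+c\tau$ and $\mu'=1+2c\tau$ gives
$$u(t)\le u_{1+c\tau}(t)\le C\tau^{-\beta}.$$
A convex combination of solutions is a supersolution, so
$$u(t)\le\frac{c\tau}{\delta+c\tau}u_{1-\delta}(t)+\frac\delta{\delta+c\tau}u_{1+c\tau}(t).$$
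These two estimates prove (4.1).

The power mean $H$ is concave and satisfies $H_\xi\xi^p+H_\zeta\zeta^p=H^p$. By (2.4), the left side of (4.2) is a supersolution. It therefore suffices to check (4.2) at time $T/2$.

By Lemma 4, $z=u(\cdot,T/2)^{1-p}$ satisfies $|\nabla z|+|\nabla^2z|\le Cz$. Thus
$$\tfrac12\big(z(x+h)+z(x-h)\big)\le(1+C|h|^2)z(x)\qquad(|h|\le1).$$
So the left side of (4.2) at time $T/2$ is at least $(1-k|h|^2)u(x,T/2)$. Finally, $\mu u\ge u_\mu$ for $0<\mu\le1$, because $\mu u$ is a supersolution. ∎

**Proof of Theorem 2.** *Part 1.* The function $\lambda\mapsto T(\lambda\phi)$ is nonincreasing. By Lemma 5, it is finite as soon as $\lambda(P_1*\phi)(0)>\kappa$. By Lebesgue's theorem it is differentiable at almost every point of the half-line where it is finite. Each such point gives a regular datum.

Now let $\phi\in C_c^2$. Since $\Lambda\phi<0$ wherever $\phi=0$, the set $\{\Lambda\phi+\phi\ge0\}$ is a compact subset of $\{\phi>0\}$. Hence $\Lambda\phi+\phi\le\lambda^{p-1}\phi^p$ for all large $\lambda$. For these $\lambda$, the function $e^t\lambda\phi$ is a subsolution, and so $T(\lambda\phi)\le t+T(e^t\lambda\phi)$ for all $t\ge0$. Thus $T(\lambda\phi)$ is Lipschitz in $\log\lambda$ for large $\lambda$.

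*Part 2* is contained in (4.1).

*Part 3.* Let $\operatorname{supp}u_0\subset B_R$. Let $\Sigma\supset B_R$ be a half-space and $y\mapsto y^*$ the reflection in its boundary. The property "$f(y)\ge f(y^*)$ for $y\in\Sigma$" holds for $\mu u_0$. It is preserved by $f\mapsto f^p$ and by convolution with $P_t$, so it holds for $u_\mu(t)$. For $|x|>R$, choose the reflection that exchanges $x$ and $Rx/|x|$. It follows that $u_\mu(t)$ attains its maximum in $\overline{B_R}$.

For $t$ near $T$, let $x_t\in\overline{B_R}$ be a maximum point of $u_{1-k\tau}(t)$. We have $H(\xi,\zeta)\le2^\beta\xi$. So (4.2), (2.3) and regularity give, for $|h|\le\sqrt\tau$,
$$u(x_t+h,t)\ge2^{-\beta}\kappa\,(T_{1-k\tau}-t)^{-\beta}\ge c\tau^{-\beta}.$$
Hence $\int_{B_{R+1}}u(t)^p\ge c\tau^{N/2-\beta-1}$ on some interval $[t_1,T)$. By (2.1) and (2.2), for each $x$,
$$u(x,t)\ge c(x)\int_{t_1}^t(t-\sigma)(T-\sigma)^{N/2-\beta-1}d\sigma .$$
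Since $N/2-\beta\le-1$, the right side tends to infinity by monotone convergence. ∎

## 5. Proof of Theorem 3

In this section $t$ is close to $T$ and all functions are on $\mathbb R^N$. Put $v=\beta u^{1-p}$, so that
$$u=\kappa v^{-\beta},\qquad v_t=-1+u^{-p}\Lambda u. \tag{5.1}$$

### 5.1. The value at the origin

Taking $x=0$ in (4.2) gives $u(h,t)\ge u_{1-k|h|^2}(0,t)$. With (2.3) and regularity, this yields
$$u(h,t)\ge c(\tau+|h|^2)^{-\beta}\qquad\text{for small }|h|. \tag{5.2}$$
With (4.1), it yields
$$0\le u(0,t)-u(h,t)\le C\tau^{-\beta}\min\{1,|h|^2/\tau\}\qquad\text{for all }h.$$
Therefore $0\le\Lambda u(0,t)\le C\tau^{-\beta-s}$. Integrating (5.1) from $t$ to $T$ and using (2.3), we get
$$v(0,t)=\tau+O(\tau^{2-s}),\qquad\text{and so}\qquad(p-1)\tau\|u(t)\|_\infty^{p-1}\to1. \tag{5.3}$$

### 5.2. Derivative bounds

We claim that for every $\alpha>1/2$ and $j\ge1$,
$$|\nabla^ju|\le C\tau^{-j\alpha}u. \tag{5.4}$$

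Let $\mathcal L=\partial_t+\Lambda-pu^{p-1}$. For $\gamma>1$ and $t$ near $T$, (5.3) gives
$$\mathcal L(\tau^{-\gamma}u)=\big(\gamma-(p-1)\tau u^{p-1}\big)\tau^{-\gamma-1}u\ge\tfrac{\gamma-1}2\tau^{-\gamma-1}u .$$
So if $|f|\le Cu$ on compact time intervals, comparison gives
$$\mathcal Lf\le C\tau^{-\gamma-1}u\quad\Longrightarrow\quad f\le C'\tau^{-\gamma}u. \tag{5.5}$$

Let $e$ be a unit vector. Then $\mathcal Lu_{ee}=p(p-1)u^{p-2}u_e^2$. The function $(\xi,\zeta)\mapsto\zeta^2/\xi$ is convex for $\xi>0$, so (2.4) gives $\mathcal L(u_e^2/u)\le(p-1)u^{p-2}u_e^2$. Thus
$$Q=p\,u_e^2/u-u_{ee}=u^pv_{ee}$$
satisfies $\mathcal LQ\le0$. By Lemma 4 and (5.5) with $\gamma=2\alpha$, we get $v_{ee}\le\lambda^2v$, where $\lambda=C\tau^{-\alpha}$.

On each line in direction $e$, the function $y=v_e/v$ then satisfies $y'\le\lambda^2-y^2$. If $|y|>\lambda$ somewhere, $y$ would become infinite at a finite distance in one of the two directions. Hence $|y|\le\lambda$, which proves (5.4) for $j=1$.

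Let $j\ge2$ and let $f$ be a derivative of $u$ of order $j$. Then $\mathcal Lf$ is a linear combination of terms $u^{p-n}\partial^{j_1}u\cdots\partial^{j_n}u$ with $n\ge2$, $j_i\ge1$ and $\sum j_i=j$. By induction,
$$|\mathcal Lf|\le Cu^p\tau^{-j\alpha}\le C\tau^{-j\alpha-1}u.$$
Applying (5.5) to $\pm f$ proves (5.4).

### 5.3. Proof of part 1

Fix $\alpha>1/2$ with $(2+2s)\alpha<2$ and $(3+2s)\alpha<5/2$. This is possible because $s<1$. The inequality $\|\Lambda f\|_\infty\le C\|f\|_\infty^{1-s}\|\nabla^2f\|_\infty^s$, together with (4.1) and (5.4), gives
$$\|\nabla^j\Lambda u\|_\infty\le C\tau^{-\beta-(j+2s)\alpha}.$$
Fix $R>0$. In the region $|x|\le R\sqrt\tau$, (5.2) gives $u^{-p}\le C_R\tau^{\beta+1}$. By (5.1), (5.4) and the Leibniz rule,
$$|\partial_t\nabla^jv|\le C_R\tau^{1-(j+2s)\alpha}\qquad(|x|\le R\sqrt\tau,\ j=2,3).$$

For $j=2$ the right side is integrable in time, so $v_{rr}(0,t)$ has a finite limit $2A$. By (2.3), Proposition 7 applies at $x=0$ for $t$ near $T$. It gives $v_{rr}(0,t)=(w/u^p)(0,t)\ge c$. Hence $A>0$.

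For $j=3$ the exponent is greater than $-3/2$. The region shrinks as $t$ increases, so we may integrate in time at fixed $x$. This gives $|\nabla^3v|=o(\tau^{-1/2})$ uniformly in the region. Taylor's formula and (5.3) now give
$$v(x,t)=\tau+A|x|^2+o(\tau)\qquad(|x|\le R\sqrt\tau).$$
This proves part 1 locally uniformly in $y$. The convergence is uniform because the functions are nonnegative and radially nonincreasing, and the limit vanishes at infinity.

For the remaining parts, put $U(y,\sigma)=\kappa(\sigma+A|y|^2)^{-\beta}$, so that $-U_\sigma=U^p$. We also use the following elementary fact.

**(M)** If radially nonincreasing functions converge in $\mathcal D'(\mathbb R^N\setminus\{0\})$ to a continuous function, then they converge locally uniformly in $\mathbb R^N\setminus\{0\}$.

### 5.4. Proof of part 2

Let $(x_n,t_n)\to(0,T)$. By part 1, it suffices to treat the case where $r_n=|x_n|>0$ and $\sigma_n=(T-t_n)/r_n^2\to0$. Define
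$$U_n(y,\sigma)=r_n^{2\beta}u(r_ny,T-r_n^2\sigma),\qquad0<\sigma\le1 .$$
Then $-\partial_\sigma U_n+r_n^{2-2s}\Lambda U_n=U_n^p$, and $U_n\to U$ pointwise by part 1. By Theorem 1, (4.1) and monotonicity,
$$U_n\le C\big(\sigma+\min\{|y|^2,1\}\big)^{-\beta}.$$
This bound is integrable on $B_1\times(0,1)$, because $2\beta<N+2$.

Let $\psi\in C_c^\infty(\mathbb R^N\setminus\{0\})$. Since $\Lambda\psi\in L^1\cap L^\infty$,
$$\int U_n(\sigma_n)\psi=\int U_n(1)\psi+\int_{\sigma_n}^1\!\!\int U_n^p\psi+O(r_n^{2-2s}).$$
By dominated convergence, the right side tends to $\int U(1)\psi+\int_0^1\!\int U^p\psi=\int U(0)\psi$. By (M), $r_n^{2\beta}u(x_n,t_n)\to\kappa A^{-\beta}$, as required.

It remains to show that $u(x,T)$ exists for $x\ne0$. For $|y|\le|x|/2$ we have $P_{t-\sigma}(x-y)\asymp t-\sigma$. Since $u(x,t)$ stays bounded, (2.2) implies
$$\int_0^T(T-\sigma)\int_{B_{|x|/2}}u^p\,dy\,d\sigma<\infty.$$
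Outside $B_{|x|/2}$, $u^p$ is bounded. So both parts of the integral in (2.2) converge as $t\to T$, by dominated convergence.

### 5.5. Proof of part 3

Now $\theta=\beta-N/2\ge1$. Let $S_t=\{x:u(x,t)^{p-1}>\Gamma\tau^{-b}\}$. By (3.1), (4.1) and radial monotonicity, for $t$ near $T$,
$$S_t\subset\{|x|^2\le C\tau^b\},\qquad u\le C(\tau+|x|^2)^{-\beta}\ \text{ in }S_t. \tag{5.6}$$
Since $b<1$, part 1 shows that $\sqrt\tau\,y\in S_t$ for each fixed $y$ and all $t$ near $T$.

Differentiating $\int U(y,\sigma)\,dy=m_A\sigma^{-\theta}$ at $\sigma=1$ gives $\int U(y,1)^pdy=\theta m_A$. So for bounded continuous $\chi$, dominated convergence yields
$$\int_{S_t}u^p\chi=\tau^{-\theta-1}\big(\theta m_A\chi(0)+o(1)\big).$$

Let $\omega=(1+|x|^2)^{-(N+2s)/2}$. Let $\mathcal C$ be the class of smooth $\chi$ with $|\nabla^j\chi|\le C_j\omega$ for all $j\ge0$. It contains $\omega$ and $C_c^\infty$. It is also invariant under $\Lambda$: use Taylor's formula for $|x-y|\le1$, and $\omega*\omega\le C\omega$ for the rest.

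Put $Y(t)=\int u\omega$. Outside $S_t$ we have $u^p\le\Gamma\tau^{-b}u$. So for $\chi\in\mathcal C$,
$$\frac d{dt}\int u\chi=\tau^{-\theta-1}\big(\theta m_A\chi(0)+o(1)\big)+O(\tau^{-b}Y).$$
Taking $\chi=\omega$ and using Gronwall's lemma with $b<1$ gives $Y\le C\tau^{-\theta}$. The last term is therefore $o(\tau^{-\theta-1})$, and
$$\int u\chi=\tau^{-\theta}\big(m_A\chi(0)+o(1)\big)\qquad(\chi\in\mathcal C). \tag{5.7}$$

Finally, let $0\le\psi\in C_c^\infty(\mathbb R^N\setminus\{0\})$ and $Z(t)=\int u\psi$. By (5.6), $S_t$ misses the support of $\psi$ for $t$ near $T$. Hence $\int u^p\psi=\zeta(t)Z$ with $0\le\zeta\le\Gamma\tau^{-b}$. Applying (5.7) to $\chi=-\Lambda\psi$, we obtain
$$Z'-\zeta Z=\tau^{-\theta}\Big(c_{N,s}m_A\int\frac{\psi(x)}{|x|^{N+2s}}dx+o(1)\Big).$$
The integrating factor $\exp\int_t^T\zeta$ tends to $1$, while $\int_\tau^1\sigma^{-\theta}d\sigma\to\infty$. Therefore
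$$Z(t)\Big/\int_\tau^1\sigma^{-\theta}d\sigma\ \longrightarrow\ c_{N,s}m_A\int\frac{\psi(x)}{|x|^{N+2s}}dx .$$
Part 3 follows from (M). ∎

## References

1. R. M. Blumenthal, R. K. Getoor, *Some theorems on stable processes*, Trans. Amer. Math. Soc. 95 (1960).
2. H. Brezis, T. Cazenave, Y. Martel, A. Ramiandrisoa, *Blow up for $u_t-\Delta u=g(u)$ revisited*, Adv. Differential Equations 1 (1996).
3. J. Bricmont, A. Kupiainen, *Universality in blow-up for nonlinear heat equations*, Nonlinearity 7 (1994).
4. G. Chen, J. Wei, Y. Zhou, *Finite time blow-up for the fractional critical heat equation in $\mathbb R^n$*, Nonlinear Anal. 193 (2020).
5. B. Deng, Y. Sire, J. Wei, K. Wu, *Classification of blow-ups and monotonicity formula for half-Laplacian nonlinear heat equation*, Calc. Var. Partial Differential Equations 60 (2021).
6. B. Dyda, A. Kuznetsov, M. Kwaśnicki, *Fractional Laplace operator and Meijer G-function*, Constr. Approx. 45 (2017).
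7. R. Ferreira, A. de Pablo, *Blow-up rates for a fractional heat equation*, Proc. Amer. Math. Soc. 149 (2021).
8. A. Friedman, B. McLeod, *Blow-up of positive solutions of semilinear heat equations*, Indiana Univ. Math. J. 34 (1985).
9. N. I. Kavallaris, A. A. Lacey, C. V. Nikolopoulos, *On the quenching of a nonlocal parabolic problem arising in electrostatic MEMS control*, Nonlinear Anal. 138 (2016).
10. N. Korevaar, *Convex solutions to nonlinear elliptic and parabolic boundary value problems*, Indiana Univ. Math. J. 32 (1983).
11. H. Matano, F. Merle, *Threshold and generic type I behaviors for a supercritical nonlinear heat equation*, J. Funct. Anal. 261 (2011).
12. F. Merle, H. Zaag, *Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$*, Duke Math. J. 86 (1997).
13. M. Pérez-Llanos, J. D. Rossi, *Blow-up for a non-local diffusion problem with Neumann boundary conditions and a reaction term*, Nonlinear Anal. 70 (2009).
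14. P. Quittner, Ph. Souplet, *Superlinear Parabolic Problems*, 2nd ed., Birkhäuser, 2019.
15. Y. Sire, J. Wei, K. Wu, Z. Ye, *Giga-Kohn-type results for the fully fractional heat equation*, arXiv:2607.16785.
16. M. Struwe, *The existence of surfaces of constant mean curvature with free boundaries*, Acta Math. 160 (1988).
17. S. Sugitani, *On nonexistence of global solutions for some nonlinear integral equations*, Osaka J. Math. 12 (1975).
18. F. B. Weissler, *Single point blow-up for a semilinear initial value problem*, J. Differential Equations 55 (1984).
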